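\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}

\begin{document}

\begin{center}
\textbf{WHICH MANIFOLDS ARE INTERSECTIONS OF QUADRICS?}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Introduction.}

A system of $k\ge 1$ homogeneous quadrics in $\R^n$ that meet transversally away from the origin determines two closed manifolds: its intersection $Z$ with the unit sphere, and the projective variety $X=Z/\pm1$. The basic problem about them is to say which manifolds occur.

For one quadric, $Z$ is a product of two spheres. For two, L\'opez de Medrano treated the coaxial (simultaneously diagonal) case in [LdM1] and, with G\'omez Guti\'errez, the general case in [GG-LdM]. Leaving aside some cases of low dimension or connectivity, $Z$ is the unit tangent bundle of a sphere, a product of two or three spheres, or a connected sum of an odd number of sphere products.

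For more equations the subject has followed two lines. The first keeps the quadrics coaxial, so that $Z$ is governed by a simple polytope. Bosio and Meersseman [B-M] showed that the homology can then be very complicated. Gitler and L\'opez de Medrano [G-LdM] proved that large families are nevertheless connected sums of sphere products, and they singled out the lack of normal forms as the obstacle to going further. This line continues in [C-F-W], [LdM2], [MS-T] and [Ko-Pa]. The second line admits arbitrary quadrics and studies the homology and connectivity of their intersections ([A-L], [L-L], [Le]).

In this article we solve the problem for arbitrary quadrics when the number of equations is left free. The results are of three kinds:

1) In sections 1 and 2.1 we obtain a necessary and sufficient condition:

\textbf{Theorem.} \textit{A closed manifold is diffeomorphic to one of the manifolds $X$ if, and only if, it is the boundary of a compact manifold $W$ whose tangent bundle is stably a sum of copies of a single line bundle $L$. The manifolds $Z$ are the double coverings of these boundaries defined by $L$.}

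This is Theorem 2.1. The manifold $W$ also takes the place of a normal form: up to a suitable cobordism, it classifies the systems of quadrics up to deformation and stabilization (Theorem 2.2).

2) In section 2.2 we show that in the main cases the condition can be read off from the manifold itself:

\textbf{Theorem.} \textit{A simply connected closed manifold of positive dimension is diffeomorphic to the set of real points of a nonsingular complete intersection of quadrics if, and only if, it is stably parallelizable. In particular, every exotic sphere is obtained in this way. So is every closed $3$-manifold, orientable or not.}

No bounding condition is left in this statement. It covers, for instance, the exotic $8$-sphere, which bounds no parallelizable manifold. The reason is the Kahn-Priddy theorem.

3) In section 3 we return to the manifolds of [LdM1] and [G-LdM] and determine which of them can occur:

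\textbf{Theorem.} \textit{A connected sum of $g$ sphere products is diffeomorphic to one of the manifolds $Z$ if, and only if, $g$ is odd.}

Let us separate what is new from what is borrowed. That every closed manifold is a real algebraic variety is the theorem of Nash and Tognoli ([N], [T]). Complete intersections of unrestricted degree were studied by Seifert [Se], Akbulut and King [A-K], and Bochnak and Kucharz [B-K]. Our passage from cobordisms to equations of high degree belongs to that tradition, and we claim no originality for it.

The difficulty is to reach degree two without losing transversality or acquiring new points. The Veronese embedding makes any variety an intersection of quadrics ([Mu]), but in general not a complete one. The familiar affine device of naming the products $y=x_ix_j$ needs, once homogenized, a coordinate that vanishes nowhere on $X$, and this forces $Z$ to be disconnected. Our main new step (Theorem 1.1) replaces that coordinate by Clifford multiplication, which is invertible at every point of the sphere. Clifford modules have been used before to define particular systems of quadrics, notably in [F-K-M].

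Our systems have many equations and are not coaxial. We do not determine the manifolds that occur for a fixed $k\ge3$, nor those that occur for coaxial systems.

Section 0 fixes the notation, and the appendix contains two standard facts needed in section 3.

\section*{0. Preliminaries.}

\subsection*{0.1 Basic definitions.}

All manifolds are smooth. We write $P^{n-1}$ for the real projective space of $\R^n$ and $\gamma$ for its tautological line bundle.

A system $f=(f_1,\dots,f_k)$ of real forms on $\R^n$, with $k\ge1$, is \textit{regular} if the differentials $df_j$ are linearly independent at every common zero other than the origin. Its zero sets
$$Z(f)\subset S^{n-1},\qquad X(f)\subset P^{n-1}$$
are then closed manifolds of dimension $d=n-1-k$, if they are not empty. The first is the double covering of the second defined by $\gamma$. The letter $Q$ is reserved for systems of quadratic forms.

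More generally, a smooth map $P^{n-1}\to\R^k$ is \textit{regular} if $0$ is a regular value. Forms of even degree are regarded as maps on $P^{n-1}$ by restricting them to the unit sphere. Regular maps form an open set in the $C^1$ topology, and along a path of regular maps the zero set moves by an ambient isotopy. Two regular maps joined by such a path are \textit{smoothly isotopic}. Two systems of quadrics are \textit{rigidly isotopic} if they are joined by a path of regular systems of quadrics.

By Bertini's theorem, a generic small perturbation of $Q$ defines a nonsingular complex complete intersection. So, up to diffeomorphism, the manifolds $X(Q)$ are exactly the real loci of nonsingular complete intersections of quadrics defined over $\R$.

Systems of forms of even degree are $C^1$-dense among all smooth maps $P^{n-1}\to\R^k$. Indeed, lift the map to the sphere, approximate it by a polynomial map, take the even part, and make this homogeneous by inserting powers of $|x|^2$.

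\subsection*{0.2 Clifford multiplication and line bundles.}

Let $E$ be the exterior algebra of $\R^n$ with its usual inner product. For $x\in\R^n$ let $B(x)$ be the sum of exterior multiplication by $x$ and contraction with $x$. Then $B(x)$ is a symmetric operator on $E$, it depends linearly on $x$, and
$$B(x)^2=|x|^2 I.$$
We fix a unit vector $v\in E$.

The map $x\otimes u\mapsto B(x)u$ trivializes $\gamma\otimes E$, so $2^n\gamma$ is trivial on $P^{n-1}$. Hence every line bundle $L$ over a compact manifold has a trivial multiple $2^jL$.

We write $\xi\sim\eta$ when two vector bundles become isomorphic after adding trivial bundles, possibly of different ranks. Thus $TP^{n-1}\sim n\gamma$. Recall that a stably trivial bundle is trivial if its rank exceeds the dimension of the base.

Let $X$ be a closed manifold with a line bundle $L$. A \textit{filling} of $(X,L)$ is a compact manifold $W$ with $\partial W=X$, together with an extension of $L$ to $W$ such that
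$$TW\sim rL\qquad\hbox{for some integer }r\ge0.$$

\section*{1. Lowering the degree.}

Fix $n$ and $e\ge1$. We use words $\alpha=i_1\cdots i_t$ in the letters $1,\dots,n$, and write $|\alpha|=t$ and $x^\alpha=x_{i_1}\cdots x_{i_t}$. For every word with $1\le|\alpha|\le 2e$ we introduce a new variable $z_\alpha\in E$. Together these form a vector $z\in\R^N$. For the empty word we put $z_\emptyset=B(x)v$, which is linear in $x$ and is not a new variable.

For $s\in[0,1]$, let $A_s$ be the system of $N$ quadratic forms in $(x,z)$ given by the components of
$$B(x)z_{\alpha i}-s\,x_iz_\alpha,\qquad 0\le|\alpha|<2e,\quad 1\le i\le n,$$
and let
$$H_s=|z|^2-(s^2+s^4+\dots+s^{4e})\,|x|^2 .$$

For $x\ne0$ the equations $A_s=0$ are linear in $z$. Their matrix is block triangular, with the invertible operator $B(x)$ on the diagonal. So over $\{x\ne0\}$ they cut out transversally the graph $\Gamma_s$ of
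$$z_\alpha=s^{|\alpha|}\,x^\alpha\,B(x)^{1-|\alpha|}\,v. \eqno(1)$$
On this graph $|z_\alpha|^2=s^{2|\alpha|}(x^\alpha)^2|x|^{2-2|\alpha|}$. The sum of $(x^\alpha)^2$ over the words of length $t$ is $|x|^{2t}$, so
$$H_s=0\quad\hbox{on }\Gamma_s.$$
The equations $A_s=0$ also have unwanted solutions with $x=0$. The form $H_s$ is positive on all of them except the origin, and this allows us to remove them without spending another equation:

\textbf{Lemma 1.} \textit{Let $f=(f_1,\dots,f_k)$ be a regular system of forms on $\R^n$, and let $\Phi_1,\dots,\Phi_k$ be smooth functions on $\R^{n+N}\setminus\{0\}$. Assume that $\Phi_1(0,z)=0$ and that, on $\Gamma_s$, each $\Phi_j$ is a positive smooth function times $f_j(x)$. Then the equations}
$$\Phi_1+H_s=0,\quad \Phi_2=0,\quad\dots,\quad \Phi_k=0,\quad A_s=0 \eqno(2)$$
\textit{have independent differentials at their solutions, and these solutions are the points of $\Gamma_s$ with $f(x)=0$.}

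\textbf{Proof:} If $x=0$, the first equation reads $|z|^2=0$, so there are no such solutions. If $x\ne0$, the last $N$ equations cut out $\Gamma_s$ transversally. On $\Gamma_s$, which has $x$ as a coordinate, the first $k$ equations are positive multiples of those of $f$. \textbf{QED}.

\textbf{Theorem 1.1.} \textit{Let $f$ be a regular system of forms, at least one of which has even degree, with $X(f)$ not empty. Then there is a regular system of quadrics $Q$ such that a linear projection maps $X(Q)$ isomorphically onto $X(f)$, as real algebraic varieties. This isomorphism identifies the tautological line bundles, so $Z(Q)$ is diffeomorphic to $Z(f)$.}

\textbf{Proof:} Multiplying by powers of $|x|^2$, we may assume that every $f_j$ has degree $2e$ or $2e-1$, and that $f_1$ has degree $2e$. Write $f_j=\sum c_{j\alpha}x^\alpha$, where $\alpha$ runs over the words of length $\deg f_j$ and the coefficients are symmetric in the letters. Put
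$$F_j=\sum_\alpha c_{j\alpha}\,\langle z_\alpha,B(x)v\rangle\qquad\hbox{if }\deg f_j=2e, \eqno(3)$$
$$F_j=\sum_\alpha c_{j\alpha}\,\langle z_\alpha,v\rangle\qquad\hbox{if }\deg f_j=2e-1.$$
These are quadratic and linear forms in $(x,z)$, respectively, and $F_1(0,z)=0$. Since $B(x)$ is symmetric, (1) shows that in both cases
$$F_j=f_j(x)\,\langle B(x)^{2-2e}v,v\rangle=|x|^{2-2e}f_j(x)\qquad\hbox{on }\Gamma_1.$$

By Lemma 1 with $\Phi=F$ and $s=1$, the system (2) is regular and its zero set is the graph of (1) over that of $f$. The linear equations in it, if there are any, are independent by regularity. We restrict the quadratic ones to the subspace that they define and call the result $Q$.

The map (1) is rational, homogeneous of degree one, and has no real poles outside the origin. It therefore provides the inverse of the projection $(x,z)\mapsto x$, and this projection maps tautological lines isomorphically onto tautological lines. \textbf{QED}.

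The construction also works in families. For $m\ge1$, define the \textit{stabilization} $Q^{(m)}$ of a regular system $Q$ by adding variables $z_1,\dots,z_m\in E$ and taking the equations
$$Q_1(x)+|z|^2=0,\quad Q_2(x)=\dots=Q_k(x)=0,\quad B(x)z_1=\dots=B(x)z_m=0.$$
It is regular, and its zero set is that of $Q$, placed in the subspace $z=0$.

\textbf{Theorem 1.2.} \textit{If two regular systems of quadrics $Q$ and $Q'$ are smoothly isotopic, then $Q^{(m)}$ and $Q'^{(m)}$ are rigidly isotopic for some $m$.}

\textbf{Proof:} Regular maps form an open set and polynomial maps are dense. So we may replace the given path by a broken line $f_t$ of regular systems of forms of one degree $2e$, with the same ends. Put $Q_t=(1-t)Q+tQ'$ and write
$$f_t=|x|^{2e-2}Q_t+g_t,\qquad g_0=g_1=0.$$
Let $G_t$ be obtained from $g_t$ by formula (3). By Lemma 1, the systems (2) with $s=1$ and $\Phi=Q_t(x)+G_t(x,z)$ form a path of regular systems of quadrics.

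At its first end $\Phi=Q(x)$. Keep this $\Phi$ and let $s$ decrease from $1$ to $0$. Lemma 1 still applies, and we arrive at $Q^{(m)}$, where $m$ is the number of variables $z_\alpha$. In the same way the other end is joined to $Q'^{(m)}$. \textbf{QED}.

\section*{2. Filling in and capping off.}

\subsection*{2.1 Fillings as normal forms.}

Fix $n$ and $k$, and write $P=P^{n-1}$. A \textit{framed filling} in $P$ is a compact submanifold $W$ of codimension $k-1$, with boundary, together with a trivialization of its normal bundle. Since $TW\sim n\gamma$, it is a filling of $(\partial W,\gamma)$.

Two framed fillings $W_0,W_1$ are \textit{concordant} if they are the ends of a compact framed submanifold with corners $U\subset P\times[0,1]$, a product near its ends, such that the rest of $\partial U$ is the track $T$ of an isotopy from $\partial W_0$ to $\partial W_1$.

Let $e_1$ be the first basis vector of $\R^k$ and let $R=\{te_1:t\le0\}$. By Sard's theorem, a regular map $f$ becomes transverse to $R$ after an arbitrarily small rotation of $\R^k$. Then
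$$W(f)=f^{-1}(R)$$
is a framed filling, and its boundary is the zero set of $f$. The next lemma is the Pontryagin-Thom construction for the pair $(R,0)$.

\textbf{Lemma 2.} \textit{Every framed filling is $W(f)$ for some regular map $f$. Two regular maps are smoothly isotopic if, and only if, their framed fillings are concordant.}

\textbf{Proof:} Enlarge $W$ by an open exterior collar to a framed submanifold $W^+$, and identify a tubular neighborhood of it with $W^+\times\R^{k-1}$. Choose a function $h$ on $W^+$ that is negative in the interior of $W$, positive outside $W$, and has $0$ as a regular value. On the neighborhood put $G(p,y)=(h(p),y)$. Let $\lambda$ be a function with values in $[0,1]$, compactly supported in the neighborhood and equal to $1$ near $W$. Define
$$f=\lambda G+(1-\lambda)e_1 .$$
A segment from a point outside $R$ to $e_1$ does not meet $R$. Hence $f^{-1}(R)=W$, and $f=G$ near $W$. This proves the first statement.

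A smooth isotopy can be made transverse to $R$ without moving its ends, and the preimage of $R$ is then a concordance.

Conversely, let $U$ be a concordance from $W(f_0)$ to $W(f_1)$. Carry out the same construction on $U$, choosing $G$ to agree with $f_0$ and $f_1$ at the two ends. We obtain a map $P\times[0,1]\to\R^k$ with regular zero set $T$. Since $T\to[0,1]$ is a submersion, this is a path of regular maps. Its ends are $\lambda f_i+(1-\lambda)e_1$. On the segment joining such an end to $f_i$, all the maps have the same preimage of $R$ and agree near it, so they are regular. \textbf{QED}.

\textbf{Theorem 2.1.} \textit{Let $X$ be a non-empty closed manifold with a line bundle $L$. The following are equivalent:}

\textit{a) $(X,L)$ is isomorphic to $(X(Q),\gamma)$ for a regular system of quadrics $Q$.}

\textit{b) $(X,L)$ is isomorphic to $(X(f),\gamma)$ for a regular system of forms $f$, at least one of which has even degree.}

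\textit{c) $(X,L)$ has a filling.}

\textit{Consequently, the manifolds $Z(Q)$ are, up to diffeomorphism, the double coverings associated to the pairs $(X,L)$ that have a filling.}

\textbf{Proof:} Theorem 1.1 shows that b) implies a). The framed filling $W(Q)$ shows that a) implies c).

Assume c). Let $W$ be a filling with $TW\sim rL$, and let $d=\dim X$. The bundle $L$ is induced by a map $W\to P^{j-1}$ for some $j$, so $2^jL$ is trivial. Choose
$$n\equiv r \pmod{2^j},\qquad n\ge\max(j,\,2d+5).$$
By general position, the map $W\to P^{j-1}\subset P^{n-1}$ is homotopic to an embedding. Its normal bundle $\nu$ satisfies
$$TW\oplus\nu\sim nL\sim rL\sim TW,$$
so $\nu$ is stably trivial. Its rank $n-d-2$ exceeds $\dim W=d+1$, so it is trivial.

Thus $W$ is a framed filling in $P^{n-1}$, with $\gamma|_W\cong L$. By Lemma 2, $X$ is the zero set of a regular map $P^{n-1}\to\R^{n-1-d}$. A sufficiently close $C^1$-approximation by forms of even degree is regular and has an isotopic zero set. This gives b). \textbf{QED}.

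Framed fillings can be stabilized too. We regard $W\subset P^{n-1}$ as a submanifold of the projective space of $\R^n\times E^m$, and complete its framing by the differentials of $B(x)z_1,\dots,B(x)z_m$. Call the result $W^{(m)}$. If $Q$ is transverse to $R$, the equations give $W(Q^{(m)})=W(Q)^{(m)}$.

\textbf{Theorem 2.2.}

\textit{1) Two regular systems of $k$ quadrics in $\R^n$ become rigidly isotopic after a finite sequence of stabilizations if, and only if, their framed fillings become concordant after such a sequence.}

\textit{2) For every framed filling $W$ there is an $m$ such that $W^{(m)}$ is concordant to the framed filling of a regular system of quadrics.}

\textbf{Proof:} Rigidly isotopic systems have concordant fillings by Lemma 2. Conversely, systems with concordant fillings are smoothly isotopic by Lemma 2, and Theorem 1.2 makes them rigidly isotopic after one more stabilization. This proves 1).

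For 2), Lemma 2 and polynomial approximation give a regular system $f$ of forms of degree $2e$, transverse to $R$, such that $W(f)$ is concordant to $W$. Let $F$ be given by (3), and put
$$\widehat f(x,z)=f(x)/(|x|^2+|z|^2)^{e-1}.$$
Start from the system of quadrics (2) with $\Phi=F$ and $s=1$. Move $\Phi$ linearly to $\widehat f$, and then let $s$ decrease to $0$. By Lemma 1 this is a smooth isotopy. Its last map is $(\widehat f+|z|^2e_1,\,A_0)$, whose framed filling is $W(f)^{(m)}$. Now apply Lemma 2. \textbf{QED}.

\subsection*{2.2 Capping off double coverings.}

A filling with trivial line bundle is stably parallelizable, and many stably parallelizable manifolds bound no such manifold. But $L$ may be trivial on $X$ without being trivial on $W$. We shall see that this removes the whole obstruction.

We use the Kahn-Priddy theorem [K-P] in its geometric form:

\textit{Every stably framed closed manifold of dimension $d\ge1$ is framed cobordant to a double covering $\widetilde Y$ of a stably framed closed manifold $Y$, where $\widetilde Y$ carries the framing lifted from $Y$.}

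Indeed, passing to the covering is the transfer $\Omega_d^{fr}(B\Z_2)\to\Omega_d^{fr}$. Kahn and Priddy prove that its image contains the $2$-primary part of the finite group $\Omega_d^{fr}$. The trivial coverings give all the multiples of $2$, and hence the odd part.

\textbf{Theorem 2.3.} \textit{Every stably parallelizable closed manifold $X$ of positive dimension is diffeomorphic to some $X(Q)$. If $H^1(X;\Z_2)=0$, stable parallelizability is also necessary.}

\textbf{Proof:} If $H^1(X;\Z_2)=0$, then $\gamma$ is trivial on $X$, and $TX\sim n\gamma$ gives the necessity.

For the sufficiency, let $d=\dim X$ and choose a stable framing of $X$. Take a framed cobordism $V$ from $\widetilde Y$ to $X$, with $\widetilde Y\to Y$ as above. Let $\Lambda$ be the line bundle over $Y$ associated to the covering, and let $\pi:D\to Y$ be its unit disk bundle. Then $\partial D=\widetilde Y$, and we put
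$$W=D\cup_{\widetilde Y}V,\qquad \partial W=X.$$

Along $\widetilde Y$, the bundle $\pi^*\Lambda$ has a tautological unit section. We use it to extend $\pi^*\Lambda$ by the trivial line bundle over $V$, and call the result $L$.

Over $D$ we have $TD\cong L\oplus\pi^*TY$. Under this isomorphism the tautological section is the normal vector of $\widetilde Y$ that points out of $D$ and into $V$. The framing of $Y$ therefore gives, for large $l$, an isomorphism
$$TD\oplus\R^l\cong L\oplus\R^{d+l}.$$
Along $\widetilde Y$ it sends that normal vector to the unit section of $L$, and it restricts to the lifted framing on $T\widetilde Y\oplus\R^l$. By the definition of a framed cobordism, the framing of $V$ is an isomorphism
$$TV\oplus\R^l\cong\R\oplus\R^{d+l}$$
with exactly this restriction to $\widetilde Y$. The two isomorphisms glue, so $TW\sim L$. Thus $W$ is a filling, and Theorem 2.1 applies. \textbf{QED}.

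Homotopy spheres are stably parallelizable ([K-M]), so all of them occur. A simply connected closed $4$-manifold occurs exactly when it is spin and has signature zero. In lower dimensions no hypothesis on the fundamental group is needed:

\textbf{Theorem 2.4.} \textit{Every closed $3$-manifold is diffeomorphic to some $X(Q)$. A closed surface is diffeomorphic to some $X(Q)$ if, and only if, its Euler characteristic is even.}

\textbf{Proof:} Every closed $3$-manifold satisfies $w_2=w_1^2$, and so has a ${\rm Pin}^-$ structure. The ${\rm Pin}^-$ cobordism group in dimension $3$ is zero ([K-T]). Hence the manifold bounds a compact $W$ with $w_2(W)=w_1(W)^2$.

A surface bounds a compact $3$-manifold $W$ exactly when its Euler characteristic is even, and bounding is necessary by Theorem 2.1. Such a $W$ also satisfies $w_2=w_1^2$, because its double does.

In both cases we discard the closed components of $W$, so that it has the homotopy type of a complex of dimension at most $3$. Let $L$ be its orientation line bundle. Then $TW\oplus L$ has $w_1=w_2=0$, and it is stably trivial because $B{\rm Spin}$ is $3$-connected. If $2^jL$ is trivial, we get $TW\sim(2^j-1)L$. So $W$ is a filling. \textbf{QED}.

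\textbf{Remarks.} 1.- A connected closed manifold $X$ is a \textit{component} of some $X(Q)$ if, and only if, $TX\sim rL$ for some line bundle $L$ and some $r$. For the sufficiency, use the filling $X\times[0,1]$.

2.- Every finitely presented group $G$ is the fundamental group of a connected $Z(Q)$ in each dimension $d\ge4$. Take a finite complex $K$ with group $G$. Project the $2$-skeleton of $K\times P^2$ to $P^2\subset P^{d+1}$ and put it in general position. A regular neighborhood of it is a filling. Its boundary has group $G\times\Z_2$, and the double covering has group $G$.

\textbf{Example: five quadrics.} Particular exotic spheres need few equations. For $u_1,\dots,u_m,a,b\in\C$ and $x_0\in\R$, consider the five real quadrics
$$x_0b=a^2,\qquad u_1^2+\dots+u_m^2+ab=0,\qquad |u|^2+|a|^2+|b|^2=x_0^2.$$
The last equation allows us to put $x_0=1$. What remains is the variety $u_1^2+\dots+u_m^2+a^3=0$, cut by a hypersurface transverse to its weighted radial flow. So the system is regular, and $X(Q)$ is the link of that singularity. For $m=5$ this is the exotic Kervaire $9$-sphere ([Bri]), which is therefore an intersection of five quadrics in $P^{14}$.

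\section*{3. Counting summands.}

We now turn to the manifolds $Z$. Cohomology is taken with $\Z_2$ coefficients, and $b(M)$ denotes the sum of the corresponding Betti numbers. The proof of the next theorem is a semicharacteristic argument of the kind used by Stong [St] for free involutions.

\textbf{Theorem 3.1.} \textit{For every regular system of quadrics, $b(Z(Q))$ is divisible by $4$. In particular, $Z(Q)$ is never a homotopy sphere.}

\textbf{Proof:} Write $X=X(Q)$, $d=\dim X$ and $w=w_1(\gamma)$. Let $r_i$ be the rank of multiplication by $w$ from $H^i(X)$ to $H^{i+1}(X)$. The Gysin sequence of the double covering gives
$$b(Z(Q))=2\Big(b(X)-\sum_i r_i\Big).$$
Since $X$ is a boundary, $b(X)\equiv\chi(X)\equiv0\pmod 2$. Poincar\'e duality gives $r_i=r_{d-1-i}$, and this finishes the proof when $d$ is even.

If $d=2c+1$, it remains to see that $r_c$ is even. It is the rank of the symmetric form
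$$\beta(a,a')=\langle a\,a'\,w,[X]\rangle,\qquad a,a'\in H^c(X).$$
Let $Y$ be a transverse hyperplane section of $X$. It is dual to $w$, and $TY\sim(n-1)\gamma$. Its Wu classes are therefore polynomials in $w$, so $v_c(Y)$ is the restriction of $u=\varepsilon w^c$ for some $\varepsilon\in\Z_2$. For every $a\in H^c(X)$ we get
$$\beta(a,a)=\langle a^2,[Y]\rangle=\langle a\,u,[Y]\rangle=\beta(a,u).$$
By Lemma A2,
$$r_c\equiv\beta(u,u)=\varepsilon\langle w^{d},[X]\rangle\pmod 2.$$
The last number is zero, because $w$ extends over a filling of $X$. \textbf{QED}.

\textbf{Theorem 3.2.} \textit{Let $1\le p_1\le\dots\le p_g\le d/2$. The connected sum}
$$M=(S^{p_1}\times S^{d-p_1})\#\dots\#(S^{p_g}\times S^{d-p_g})$$
\textit{is diffeomorphic to some $Z(Q)$ if, and only if, $g$ is odd.}

\textbf{Proof:} Since $b(M)=2g+2$, the condition is necessary by Theorem 3.1. Assume that $g$ is odd. By Theorem 2.1 it is enough to find a filling whose double covering is the boundary connected sum of the manifolds $S^{p_i}\times D^{d+1-p_i}$.

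Suppose first that only one value $p$ occurs an odd number of times among the $p_i$. This is automatic if $d\le5$. A tubular neighborhood $W_0$ of $P^p$ in $P^{d+1}$ is a filling, and its double covering is $S^p\times D^{d+1-p}$. The remaining $p_i$ come in equal pairs $(a,a)$. For each pair, take the boundary connected sum with one copy of $S^a\times D^{d+1-a}$, carrying the trivial line bundle. The result is still a filling, and each new summand appears twice in its double covering.

In the general case we may assume $d\ge6$. Put $p=p_g$ and group the other $p_i$ into pairs $(a,b)$ with $a\le b$. Then $0\le b-a<p$. For each pair, attach to $S^p$ a copy of $S^{b-a}\times S^a$, identifying $S^{b-a}\times\{*\}$ with the standard subsphere $S^{b-a}\subset S^p$. We obtain a finite complex $K$ of dimension $p$. It has a free involution, which is antipodal on $S^p$ and on the factors $S^{b-a}$, and is the identity on the factors $S^a$.

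The subspheres $S^{b-a}$ are null-homotopic in $S^p$, and
$$(S^{b-a}\times S^a)/(S^{b-a}\times\{*\})\simeq S^a\vee S^b.$$
Hence $K\simeq S^{p_1}\vee\dots\vee S^{p_g}$.

The covering $K\to K/\Z_2$ is induced by a map $K/\Z_2\to P^{d+1}$. Since $2p<d+1$, we may take this map to be an embedding. A smooth regular neighborhood $W$ of its image is a filling, because it has codimension zero in $P^{d+1}$. The double covering of $W$ is a regular neighborhood of $K$ in $S^{d+1}$. By Theorem A1, it is the required boundary connected sum. \textbf{QED}.

For coaxial quadrics, Theorem 1.3 of [G-LdM] shows that a highly connected $Z$ of even dimension at least $6$ is a connected sum of sphere products. We can now give the exact list for arbitrary quadrics.

\textbf{Theorem 3.3.} \textit{Let $c\ge3$. A $(c-1)$-connected closed $2c$-manifold is diffeomorphic to some $Z(Q)$ if, and only if, it is the connected sum of an odd number of copies of $S^c\times S^c$.}

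\textbf{Proof:} By Theorems 3.1 and 3.2, we only have to show that a $(c-1)$-connected $Z=Z(Q)$ is a sphere or a connected sum of copies of $S^c\times S^c$. The argument is classical ([K-M], [W1], [Br]).

The double covering of a filling is stably parallelizable, so $Z$ is a framed boundary. Its signature or Kervaire invariant therefore vanishes, and framed surgeries on disjoint $c$-spheres turn it into a homotopy sphere. This sphere is again a framed boundary, and it is standard because its dimension is even.

Cap off the trace of the surgeries with a disk. We see that $Z$ bounds a stably parallelizable manifold made of a $(2c+1)$-disk and $c$-handles. In this dimension the attaching spheres are unknotted and unlinked, and the framings of the handles are detected by the stable tangent bundle. So that manifold is a boundary connected sum of copies of $S^c\times D^{c+1}$. \textbf{QED}.

\textbf{Remark.} In odd dimensions exotic structures do appear among the manifolds $Z$. Let $\Sigma$ be the Milnor generator of the group $\Z_{28}$ of homotopy $7$-spheres, and let $V$ be a parallelizable manifold with boundary $\Sigma$. The boundary connected sum of $P^3\times D^5$ and $V$, with the line bundle coming from $P^3$, is a filling with $r=0$. So
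$$(S^3\times S^4)\,\#\,\Sigma\,\#\,\Sigma$$
is some $Z(Q)$. It is homeomorphic to $S^3\times S^4$, and by [Sc] it is not diffeomorphic to it.

\section*{Appendix.}

\subsection*{A1. Neighborhoods of wedges of spheres.}

The following is a special case of the uniqueness of stable thickenings ([W2]). The proof adapts that of Theorem A1 in [G-LdM] to allow a free fundamental group.

\textbf{Theorem A1.} \textit{Let $d\ge5$. Let $U\subset S^{d+1}$ be a smooth regular neighborhood of a finite complex of dimension at most $d/2$, homotopy equivalent to $S^{p_1}\vee\dots\vee S^{p_g}$ with $1\le p_i\le d/2$. Then $U$ is diffeomorphic to the boundary connected sum of the manifolds $S^{p_i}\times D^{d+1-p_i}$.}

\textbf{Proof:} By general position, the homotopy equivalence can be represented by disjoint embedded spheres in the interior of $U$, joined by arcs to a base point. Their normal bundles are stably trivial and have rank $d+1-p_i>p_i$, so they are trivial. A neighborhood $U_0$ of the spheres and arcs is thus the stated boundary connected sum, and $U_0\subset U$ is a homotopy equivalence.

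Let $C$ be the closure of $U\setminus U_0$. Both $U$ and $U_0$ have spines of codimension at least $3$. Hence the inclusions of $\partial U$, $\partial U_0$ and $C$ in $U$ induce isomorphisms of fundamental groups. Excision in the universal covering shows that $\partial U_0\subset C$ is a homotopy equivalence. By duality, so is $\partial U\subset C$.

Thus $C$ is an $h$-cobordism of dimension at least $6$. Its fundamental group is free, so its Whitehead group vanishes ([Sta]), and $C$ is a product by the $s$-cobordism theorem. \textbf{QED}.

\subsection*{A2. The parity of a rank.}

\textbf{Lemma A2.} \textit{Let $\beta$ be a symmetric bilinear form on a finite-dimensional vector space over $\Z_2$. If $\beta(a,a)=\beta(a,u)$ for all $a$, then the rank of $\beta$ is congruent to $\beta(u,u)$ modulo $2$.}

\textbf{Proof:} Split off orthonormal vectors $a_1,\dots,a_t$ until the form on their orthogonal complement is alternating. An alternating form has even rank, so the rank of $\beta$ is congruent to $t$. The hypothesis shows that $u-(a_1+\dots+a_t)$ lies in the radical. Hence $\beta(u,u)=t$ in $\Z_2$. \textbf{QED}.

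\section*{References}

\setlength{\parindent}{0pt}

[A-L] A. Agrachev and A. Lerario, \emph{Systems of quadratic inequalities}, Proc. London Math. Soc. 105 (2012), 622-660.

[A-K] S. Akbulut and H. King, \emph{Topology of Real Algebraic Sets}, MSRI Publications 25, Springer, 1992.

[B-K] J. Bochnak and W. Kucharz, \emph{Complete intersections in differential topology and algebraic geometry}, Boll. Un. Mat. Ital. B (7) 10 (1996), 1019-1041.

[B-M] F. Bosio and L. Meersseman, \emph{Real quadrics in $\C^n$, complex manifolds and convex polytopes}, Acta Math. 197 (2006), 53-127.

[Bri] E. Brieskorn, \emph{Beispiele zur Differentialtopologie von Singularit\"aten}, Invent. Math. 2 (1966), 1-14.

[Br] W. Browder, \emph{Surgery on Simply-Connected Manifolds}, Springer, 1972.

[C-F-W] L. Chen, F. Fan and X. Wang, \emph{The topology of moment-angle manifolds: on a conjecture of S. Gitler and S. L\'opez de Medrano}, Sci. China Math. 63 (2020), 2079-2088.

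[F-K-M] D. Ferus, H. Karcher and H.-F. M\"unzner, \emph{Cliffordalgebren und neue isoparametrische Hyperfl\"achen}, Math. Z. 177 (1981), 479-502.

[G-LdM] S. Gitler and S. L\'opez de Medrano, \emph{Intersections of quadrics, moment-angle manifolds and connected sums}, Geom. Topol. 17 (2013), 1497-1534; arXiv:0901.2580.

[GG-LdM] V. G\'omez Guti\'errez and S. L\'opez de Medrano, \emph{Topology of the intersections of quadrics II}, Bol. Soc. Mat. Mex. 20 (2014), 237-255.

[K-P] D. S. Kahn and S. B. Priddy, \emph{Applications of the transfer to stable homotopy theory}, Bull. Amer. Math. Soc. 78 (1972), 981-987.

[K-M] M. Kervaire and J. Milnor, \emph{Groups of homotopy spheres I}, Ann. of Math. 77 (1963), 504-537.

[K-T] R. Kirby and L. Taylor, \emph{Pin structures on low-dimensional manifolds}, London Math. Soc. Lecture Note Ser. 151 (1990), 177-242.

[Ko-Pa] V. Kovyrshina and T. Panov, \emph{New families of moment-angle manifolds diffeomorphic to connected sums of products of spheres}, arXiv:2609.19945.

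[L-L] M. Larsen and A. Lindenstrauss, \emph{The higher connectivity of intersections of real quadrics}, arXiv:math/0508388.

[Le] A. Lerario, \emph{Complexity of intersections of real quadrics and topology of symmetric determinantal varieties}, arXiv:1211.1444.

[LdM1] S. L\'opez de Medrano, \emph{Topology of the intersection of quadrics in $\R^n$}, Lecture Notes in Math. 1370, Springer, 1989, 280-292.

[LdM2] S. L\'opez de Medrano, \emph{Topology and Geometry of Intersections of Ellipsoids in $\R^n$}, Grundlehren Math. Wiss. 361, Springer, 2023.

[MS-T] A. Membrillo Solis and S. Theriault, \emph{Moment-angle manifolds associated to neighbourly triangulations of spheres}, arXiv:2605.01396.

[Mu] D. Mumford, \emph{Varieties defined by quadratic equations}, in Questions on Algebraic Varieties (C.I.M.E., Varenna, 1969), Cremonese, 1970, 29-100.

[N] J. Nash, \emph{Real algebraic manifolds}, Ann. of Math. 56 (1952), 405-421.

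[Sc] R. Schultz, \emph{On the inertia group of a product of spheres}, Trans. Amer. Math. Soc. 156 (1971), 137-153.

[Se] H. Seifert, \emph{Algebraische Approximation von Mannigfaltigkeiten}, Math. Z. 41 (1936), 1-17.

[Sta] J. Stallings, \emph{Whitehead torsion of free products}, Ann. of Math. 82 (1965), 354-363.

[St] R. E. Stong, \emph{Semi-characteristics and free group actions}, Compositio Math. 29 (1974), 223-248.

[T] A. Tognoli, \emph{Su una congettura di Nash}, Ann. Scuola Norm. Sup. Pisa 27 (1973), 167-185.

[W1] C. T. C. Wall, \emph{Classification of $(n-1)$-connected $2n$-manifolds}, Ann. of Math. 75 (1962), 163-189.

[W2] C. T. C. Wall, \emph{Classification problems in differential topology IV. Thickenings}, Topology 5 (1966), 73-94.

\end{document}
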